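\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathrm H}
\newcommand{\Inf}{\mathrm I}
\newcommand{\OO}{\mathcal O}
\newcommand{\BB}{\mathcal B}
\newcommand{\g}{\mathsf g}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Nodal sets on random covers]{Asymptotic nodal laws for eigenfunctions on random covers of closed hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Laplace eigenfunctions of bounded energy on a uniformly random cover of a closed hyperbolic surface. With probability tending to one, every eigenfunction whose eigenvalue stays above $1/4$ and away from the spectrum of the base obeys an asymptotic law for its number of nodal domains. It also obeys Berry's law for the nodal length outside a set of small relative area. Both laws follow from the convergence of each such eigenfunction, suitably normalised, to a non-degenerate Gaussian wave. The main new ingredient is an entropy argument for surface groups: any feature of an eigenfunction which survives arbitrarily strong noise comes from the base surface.
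\end{abstract}
\maketitle

\section{Introduction}
\subsection{Nodal sets and the Random Wave Model}
Let $M$ be a closed Riemannian surface and let $f$ be a real solution of $\Delta f+\lambda f=0$. We write $\mathcal L(f,U)$ for the length of the zero set of $f$ in $U\subset M$, and $\mathcal N(f)$ for the number of nodal domains. Berry's Random Wave Model \cite{B1,B2} predicts that, when the geodesic flow is chaotic, $f$ resembles a Gaussian field around a typical point. This suggests the laws
\begin{equation}\label{laws}
\mathcal L(f,M)\sim\frac{\sqrt\lambda}{2\sqrt2}\vol(M),\qquad \mathcal N(f)\sim\nu(\lambda)\vol(M),
\end{equation}
where $\nu(\lambda)$ is the density of nodal domains of the Gaussian field, in the sense of Nazarov and Sodin \cite{NS}.

On the flat torus, such laws were proved for individual eigenfunctions by Bourgain \cite{Bou} and Buckley--Wigman \cite{BW} for $\mathcal N$, and by Sartori \cite{Sa} for $\mathcal L$. These proofs rest on explicit Fourier expansions and on arithmetic, which have no counterpart on a general chaotic surface.

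Abert, Bergeron and Le Masson \cite{ABL} formulated the model in terms of local limits, as did Ingremeau \cite{In}. They also conjectured a version of it for hyperbolic surfaces of growing area at fixed energy \cite[Conjecture 2]{ABL}, and proved this version for random superpositions of eigenfunctions. For the eigenfunctions themselves, there are results on quantum ergodicity \cite{LS} and, on random covers, on sup-norms \cite{KT}.

The closest earlier work concerns graphs. Backhausz and Szegedy \cite{BS} proved that almost eigenvectors of random regular graphs converge to Gaussian waves of variance between $0$ and $1$. See \cite{DM} for other tree-like graphs, \cite{HHY,HHW} for results with variance one, and \cite{GMMS} for nodal domains.

We treat uniformly random covers of a closed hyperbolic surface, the model of \cite{MNP,MPvH}. Two difficulties arise. The fundamental group is not free, so the gluing of a cover cannot be changed locally, as the edges of a graph can. Moreover, a limit of variance zero says nothing about nodal sets, so we must work without the $L^2$ normalisation and without any a priori second moment.

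\subsection{Statement of the main results}
Let $X=\Gamma\backslash\HH$ be a closed, connected, orientable hyperbolic surface. A homomorphism $\rho\in\Hom(\Gamma,S_n)$ defines the cover
$$\pi:X_\rho=\Gamma\backslash(\HH\times[n])\to X.$$
We choose $\rho$ uniformly at random. Eigenfunctions are real and non-zero, and $\lambda_f$ is the eigenvalue of $f$.

\begin{thm}\label{nodal}
There is a continuous function $\nu:(1/4,\infty)\to(0,\infty)$ with the following property. Let $\Lambda\subset(1/4,\infty)$ be a compact set containing no eigenvalue of $X$, let $B\subset X$ be a ball or $B=X$, and let $\varepsilon>0$. With probability tending to one as $n\to\infty$, every eigenfunction $f$ on $X_\rho$ with $\lambda_f\in\Lambda$ satisfies:
\begin{enumerate}
\item $|\mathcal N(f)/\vol(X_\rho)-\nu(\lambda_f)|<\varepsilon$;
\item there is a set $E\subset X_\rho$ with $\vol(E)\le\varepsilon\vol(X_\rho)$ such that
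$$\Big|\frac1n\mathcal L\big(f,\pi^{-1}(B)\setminus E\big)-\frac{\sqrt{\lambda_f}}{2\sqrt2}\vol(B)\Big|<\varepsilon.$$
\end{enumerate}
\end{thm}

Thus the second law in \eqref{laws} holds for all these eigenfunctions at once, and so does the lower bound in the first. Some condition involving the spectrum of $X$ is needed, since eigenfunctions of $X$ lift to every cover.

To describe the local behaviour, let $\iota_i:\HH\to X_\rho$ be the map $z\mapsto[z,i]$, and put
$$f_i=f\circ\iota_i,\qquad \mu_f=\frac1n\sum_{i=1}^n\delta_{f_i}.$$
This is a probability measure on $C^\infty(\HH)$. Let $\varphi_\lambda$ be the spherical function of eigenvalue $\lambda$, with $\varphi_\lambda(0)=1$. The \emph{Gaussian wave} $\BB_\lambda$ is the centred Gaussian field with covariance $\varphi_\lambda(d(z,w))$. We write $d_P$ for the L\'evy--Prokhorov distance between laws on $C^\infty(\HH)$.

\begin{thm}\label{berry}
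Let $\Lambda$ and $\varepsilon$ be as in Theorem \ref{nodal}. With probability tending to one, for every eigenfunction $f$ on $X_\rho$ with $\lambda_f\in\Lambda$ there is $\sigma>0$ such that
$$d_P(\mu_{f/\sigma},\BB_{\lambda_f})<\varepsilon.$$
\end{thm}

Two questions are left open. We do not show that $\sigma^2$ is asymptotic to the mean square of $f$, which plays no role for nodal sets. We also do not remove the set $E$. That would require an analogue of the log-integrability estimate of \cite{Sa}.

The proofs have two parts. In section \ref{gauss} we show that the failure of Stein's identity for a local limit is measured by a field which can be recovered exactly after adding Gaussian noise of any strength. We call such a field \emph{robust}. The second part, and the main new ingredient, is the following statement, whose terms are defined in section \ref{prelim}.

\begin{prop}\label{main}
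Every typical limit is ergodic under $\Gamma$, and each of its $\Gamma$-invariant robust $\sigma$-algebras is trivial.
\end{prop}

To prove it we cut $X_\rho$ along a sparse family of long curves. A robust feature can be described with very little information, and it indicates how the two sides of the cut fit together. If it were non-trivial, a random cover could be encoded more briefly than its entropy allows.

The use of entropy to exclude local statistics goes back to Bowen \cite{Bow} and Backhausz--Szegedy \cite{BS}, although we do not use their inequalities. The low complexity of a non-linear statistic is in the spirit of \cite{CD}.

\subsection{Notation}
Let $G=\mathrm{PSL}_2(\mathbb R)$ and let $K$ be the stabiliser of a point $z_0\in\HH$. The point with polar coordinates $(\tau,\theta)$ about $z_0$ is $k_\theta d_\tau z_0$, where $k_\theta\in K$ and $d_\tau$ is a translation of length $\tau$. We write $B(R)$ for the ball of radius $R$ about $z_0$.

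From now on $\Lambda$ is a compact subset of $(1/4,\infty)$. The condition on the spectrum of $X$ is used only in section \ref{conclusion}. Constants $C,c>0$ may depend on $X$ and $\Lambda$. We write $\Ent$ for Shannon entropy, $\Inf$ for mutual information and $H_2$ for the binary entropy function. We abbreviate $\rho(\gamma)i$ to $\gamma i$. With $(\gamma F)(z)=F(\gamma^{-1}z)$, we have $\gamma f_i=f_{\gamma i}$.

\section{Preliminaries}\label{prelim}
\subsection{Random covers}
Let $\g\geq2$ be the genus of $X$. We write the standard presentation as
$$\Gamma=\langle a_1,b_1,\dots,a_{\g-1},b_{\g-1},a,b\mid bab^{-1}=\mathsf c\,a\rangle,\qquad \mathsf c=\prod_{j<\g}a_jb_ja_j^{-1}b_j^{-1}.$$
Let $P\subset\HH$ be a piecewise smooth fundamental polygon dual to this presentation, with $z_0$ in its interior. Its translates are the \emph{tiles} of $\HH$, and $\iota_i(P)$ is \emph{tile $i$} of $X_\rho$. Tile $i$ is glued along a side to tile $\gamma i$ for each generator or inverse generator $\gamma$.

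The side $P\cap b^{-1}P$ projects to a simple closed curve on $X$. One of its lifts is
$$\ell=\bigcup_{j\in\mathbb Z}a^j(P\cap b^{-1}P).$$
We call the translates of $\ell$ \emph{lines}. They are pairwise disjoint and lie within bounded distance of geodesics, and the stabiliser of $\ell$ is $\langle a\rangle$. The line $\ell$ divides $\HH$ into $\HH_+\supset P$ and $\HH_-\supset b^{-1}P$. Let $J_\pm\subset S^1$ be the corresponding open boundary arcs.

Divide each cycle of $\rho(a)$, by a fixed rule, into \emph{blocks} of $\lceil\log^2n\rceil$ consecutive points and at most one shorter block.

\begin{lem}\label{covers}
We have $|\Hom(\Gamma,S_n)|\geq n!^{2\g-1}$. There are sets $\mathcal G_n\subset\Hom(\Gamma,S_n)$, of probability tending to one, such that uniformly for $\rho\in\mathcal G_n$:
\begin{enumerate}
\item $X_\rho$ is connected and $\lambda_1(X_\rho)\geq c$;
\item there are $O(n/\log^2n)$ blocks;
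\item for each fixed $w\in\Gamma\setminus\langle a\rangle$, only $o(n)$ indices $i$ lie in the same block as $wi$.
\end{enumerate}
\end{lem}

\begin{proof}
By Frobenius' formula, the number of $\rho$ with $\rho(a)=x$ is
$$n!^{2\g-2}\sum_\chi|\chi(x)|^2\chi(1)^{2-2\g},$$
summed over the irreducible characters of $S_n$. The sum lies between $1$ and $e^{O(\sqrt n)}$, which gives the first assertion. For a uniform permutation, $2^{\#\text{cycles}}$ has mean $n+1$. Hence $\rho(a)$ has at most $n^{2/3}$ cycles with probability tending to one, and (2) follows.

We use two results of Magee, Puder and van Handel \cite[Theorems 1.1 and 1.2]{MPvH}. First, for each $x\in\mathbb C[\Gamma]$, the norm of $\rho(x)$ on vectors of sum zero converges in probability to its norm on $\ell^2(\Gamma)$. Second, with probability tending to one, $X_\rho$ and $X$ have the same spectrum below $1/4-o(1)$, with multiplicities. The second result gives (1).

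For (3), the axes of $a$ and $waw^{-1}$ have no common endpoint. So $x=a^k$ and $y=wa^kw^{-1}$ freely generate a free group for some $k$. Put $M_x=m^{-1}\sum_{j=1}^mx^j$ and define $M_y$ likewise. On $\ell^2(\langle x,y\rangle)$, let $p$ be the projection onto reduced words beginning with $y^{\pm1}$. Both $M_x^*p$ and $(1-p)M_y$ have norm at most $m^{-1/2}$. Hence
$$\|M_x^*wM_x\|=\|M_x^*M_y\|\le2m^{-1/2}\quad\text{on }\ell^2(\Gamma).$$
Let $\eta\in\{\pm1\}^n$ be constant on blocks, with independent fair signs. The number of indices in (3) is $\E_\eta\langle\rho(w)\eta,\eta\rangle$. By (2), $\|\rho(M_x)\eta-\eta\|=o(\sqrt n)$. The projection of $\eta$ onto constants has mean square norm $O(\log^2n)$. The number in question is therefore at most $(2m^{-1/2}+o(1))n$. A diagonal argument over $w$ and $m$ completes the proof.
\end{proof}

We will use the following consequence of (2) and (3). Fix $\gamma\ne\gamma'$ in $\Gamma$. For all but $o(n)$ indices $i$, the points $\gamma i$ and $\gamma'i$ are distinct, and they share a block exactly when $\gamma'\gamma^{-1}\in\langle a\rangle$. In particular, for fixed $R$, the map $\iota_i$ is injective on $B(R)$ for all but $o(n)$ indices.

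\subsection{Convergence of random fields}
For an eigenfunction $f$ put $q=|\nabla f|^2+\lambda_ff^2/2$. We call $f$ \emph{normalised} if $1$ is a median of $q$. On a connected surface every eigenfunction has a normalised multiple.

\begin{lem}\label{moment}
There is $\kappa>0$ such that, for $\rho\in\mathcal G_n$, every normalised $f$ with $\lambda_f\in\Lambda$ satisfies
$$\frac1n\sum_i\sup_{B(R)}|f_i|^\kappa\le Ce^{CR}\qquad(R\geq1).$$
\end{lem}

\begin{proof}
If $A$ is the trace-free Hessian of $f$, Bochner's formula gives
$$\tfrac12\Delta q=|A|^2-(1+\lambda_f/2)|\nabla f|^2,\qquad|\nabla q|^2=2|A|^2|\nabla f|^2.$$
This yields Dong's inequality \cite{Do}, namely $\Delta\log q\geq-(\lambda_f+2)$ where $q>0$. Put $w=(q^{\kappa/4}-1)_+$ and test the inequality against $(q^{\kappa/2}-1)_+=w^2+2w$. We obtain
$$\frac8\kappa\int|\nabla w|^2\le C\int(2w^2+1).$$
Since $w$ vanishes on half of the surface, $\int|\nabla w|^2\geq\frac12\lambda_1(X_\rho)\int w^2$. For small $\kappa$ it follows that $\int w^2\le Cn$, and so $\int|f|^\kappa\le Cn$. The local elliptic bound $\sup_{B(z,1)}|f|^\kappa\le C\int_{B(z,2)}|f|^\kappa$, valid for every $\kappa>0$, finishes the proof.
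\end{proof}

\begin{defn}\label{typical}
A random function $F\in C^\infty(\HH)$ with law $\mu$ is a \emph{typical limit}, of eigenvalue $\lambda\in\Lambda$, if the following holds along a subsequence of $n$. There are sets $\mathcal E_n\subset\mathcal G_n$ of probability at least $1/n$, and a normalised eigenfunction $f=f^\rho$ with $\lambda_f\in\Lambda$ for each $\rho\in\mathcal E_n$, such that $\lambda_f\to\lambda$ and $\mu_f\to\mu$ uniformly on $\mathcal E_n$.
\end{defn}

The law $\mu$ is $\Gamma$-invariant, and $F$ solves $LF=0$, where $L=\Delta+\lambda$. By the normalisation, $F$ is not almost surely zero. By Lemma \ref{moment} and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{growth}
F(\tau,\theta)=O_F(e^{C\tau}).
\end{equation}

\subsection{Boundary values}
Write $\lambda=s(1-s)$ with $s=\frac12+ir$ and $r>0$. For a distribution $T$ on $S^1$, its Poisson transform is
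$$\mathcal PT(\tau,\theta)=\big\langle T,\,(\cosh\tau-\sinh\tau\cos(\theta-\cdot))^{-s}\big\rangle.$$
For $v\in C^\infty(S^1)$ and a function $\psi$ on $\HH$, put $\langle\psi\rangle_v(\tau)=\int\psi(\tau,\theta)v(\theta)\,d\theta$.

We recall the classical theory \cite{He,Le}. Every solution of $LE=0$ of at most exponential growth equals $\mathcal PT_E$ for a unique distribution $T_E$. Moreover,
\begin{equation}\label{asymp}
\langle E\rangle_v(\tau)=A_+e^{-(1-s)\tau}+A_-e^{-s\tau}+O(e^{-5\tau/2}),\qquad A_+=c_sT_E(v),
\end{equation}
where $c_s\ne0$, and the expansion may be differentiated in $\tau$. In particular, $\varphi_\lambda$ and $\varphi_\lambda'$ are $O(e^{-\tau/2})$.

\begin{lem}\label{unique}
Let $E$ be as above and let $J$ be an open arc. If $\langle E\rangle_v=o(e^{-\tau/2})$ for all $v\in C_c^\infty(J)$, then $E=0$.
\end{lem}

\begin{proof}
Since $r\neq0$, both coefficients in \eqref{asymp} vanish. So $T_E=0$ on $J$. The Poisson formula then shows that $E=e^{-s\tau}\sum_{j\geq0}e^{-2j\tau}v_j(\theta)$ near $J$, with a convergent series. The vanishing of $A_-$ gives $v_0=0$. The equation $LE=0$ expresses $2j(2j+2s-1)v_j$ linearly in terms of $v_0,\dots,v_{j-1}$ and their derivatives. Thus all $v_j$ vanish, and $E=0$ by analyticity.
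\end{proof}

Let $W$ be standard circular complex white noise on $S^1$, independent of $F$. Then $\re\mathcal PW$ is a constant multiple of $\BB_\lambda$. The group $G$ acts on $W$ through the unitary principal series. This action is measure preserving and mixing, and it commutes with $\mathcal P$.

\begin{defn}
For $t>0$ and an open arc $J$, let $\mathcal A_{J,t}$ be the $\sigma$-algebra generated by the variables $(T_F+\sqrt t\,W)(v)$ with $v\in C_c^\infty(J)$. A $\sigma$-algebra $\mathcal T\subset\sigma(F)$ is \emph{robust} if, modulo null sets, it is contained in both $\mathcal A_{J_+,t}$ and $\mathcal A_{J_-,t}$ for every $t>0$.
\end{defn}

\section{De-randomisation: Gaussianity of typical limits}\label{gauss}
In this section we assume Proposition \ref{main} and prove the following.

\begin{prop}\label{classify}
Every typical limit has the law of $\phi+\sigma\BB_\lambda$, where $\sigma\geq0$ and $\phi$ is a deterministic $\Gamma$-invariant solution of $L\phi=0$.
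\end{prop}

\subsection{Spectral projections and mixing}
Let $\Omega$ be the probability space of the pair $(F,W)$. It is ergodic under $\Gamma$, being the product of an ergodic and a mixing system. Let $\mathcal H$ be the Hilbert space of fields $\Psi:\HH\times\Omega\to\mathbb C$ with
$$\Psi(\gamma z,\gamma\omega)=\Psi(z,\omega),\qquad\|\Psi\|^2=\frac1{\vol(P)}\int_P\E|\Psi(z)|^2\,dz<\infty.$$
These are the $K$-invariant vectors in $L^2(\Gamma\backslash(G\times\Omega))$, so the Laplacian in $z$ is self-adjoint on $\mathcal H$. Let $\Pi$ be the orthogonal projection onto the kernel of $L$. It preserves measurability with respect to any $\Gamma$-invariant $\sigma$-algebra. By elliptic regularity, $\Pi\Psi$ is smooth in $z$ and $\E|\Pi\Psi(z)|^2$ is bounded. Note that we do not yet know that $F\in\mathcal H$.

\begin{lem}\label{projection}
Let $\Psi\in\mathcal H$, $\Xi\in L^2(\Omega)$ and $v\in C^\infty(S^1)$. Suppose that
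$$\big\langle\E[\Xi\Psi]\big\rangle_v(\tau)=A_+e^{-(1-s)\tau}+A_-e^{-s\tau}+o(e^{-\tau/2}).$$
Then the same formula, with the same $A_\pm$, holds for $\Pi\Psi$.
\end{lem}

\begin{proof}
Let $\chi_0(\tau)$ be smooth, zero near $0$ and equal to $1$ for large $\tau$. Put
$$\alpha_\zeta=\chi_0(\tau)e^{-\zeta\tau}v(\theta),\qquad u_\zeta=(\Delta+\zeta(1-\zeta))\alpha_\zeta=O(e^{-(\re\zeta+2)\tau}).$$
For $\Psi'\in\mathcal H$, the $L^2$ norm of $\E[\Xi\Psi']$ on any unit ball is at most $C\|\Xi\|\|\Psi'\|$. So, for $\re\zeta>1$ and $\operatorname{Im}\zeta>0$, integration by parts gives
$$\int_0^\infty\chi_0e^{-\zeta\tau}\big\langle\E[\Xi\Psi]\big\rangle_v\sinh\tau\,d\tau=\int_\HH u_\zeta\,\E\big[\Xi\,(\Delta+\zeta(1-\zeta))^{-1}\Psi\big].$$
Both sides are holomorphic for $\re\zeta>1/2$, $\operatorname{Im}\zeta>0$, since $\zeta(1-\zeta)$ is not real there. Take $\zeta=s+\epsilon$, multiply by $\zeta(1-\zeta)-\lambda=-2ir\epsilon-\epsilon^2$ and let $\epsilon\downarrow0$. The spectral theorem gives
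$$-irA_+=\int_\HH u_s\,\E[\Xi\,\Pi\Psi].$$
By \eqref{asymp}, this argument also applies to $\Pi\Psi$, and the right-hand side is unchanged. So the coefficients $A_+$ agree. For $A_-$, use $\zeta=1-s+\epsilon$ in the lower half-plane.
\end{proof}

\begin{lem}\label{mixing}
Let $\Theta:G\times\Omega\to\mathbb C$ be bounded and continuous in $g$, with $\Theta(\gamma g,\gamma\omega)=\Theta(g,\omega)$. Let $m$ be its mean over $\Gamma\backslash(G\times\Omega)$. For each $k\in K$,
$$\int\E\big[\Xi(\theta)\,(\Theta(k_\theta d_\tau k)-m)\big]\,d\theta\longrightarrow0\qquad(\tau\to\infty),$$
uniformly for $\Xi$ in a compact subset of $L^2(S^1\times\Omega)$.
\end{lem}

\begin{proof}
This is the usual thickening argument \cite{EM}. It suffices to treat one $\Xi$. By the Howe--Moore theorem \cite{HM}, the ergodic action of $G$ on $\Gamma\backslash(G\times\Omega)$ is mixing. Let $h$ range over a small neighbourhood of the identity in the Borel subgroup on which $h\mapsto d_{-\tau}hd_\tau$ does not expand. As $\Gamma\backslash G$ is compact, $\Theta(k_\theta hd_\tau k)$ is close to $\Theta(k_\theta d_\tau k)$ in $L^2(\Omega)$, uniformly in $\theta$ and $\tau\geq0$. After averaging over $h$, the integral becomes a matrix coefficient of $d_\tau$, which tends to zero.
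\end{proof}

\subsection{A robust field}
Let $u=\sum_{j=1}^lc_j\delta_{z_j}$ be a real measure of finite support, and write $F(gu)=\sum c_jF(gz_j)$. The mean value property gives
$$\int_KF(gku)\,dk=\hat u\,F(gz_0),\qquad\hat u=\sum c_j\varphi_\lambda(d(z_0,z_j)),$$
and the same holds for every solution of $LF=0$. For a continuous function $\varpi$ on $\Gamma\backslash G$, set
$$\Theta(g)=\varpi(g)e^{iF(gu)},\qquad\Psi(gz_0)=\int_K\Theta(gk)\,dk.$$
Let $m$ be the mean of $\Theta$, and define
$$Q=\Pi\Psi-im\hat uF.$$

\begin{lem}\label{robust}
The $\sigma$-algebra generated by $Q$ is $\Gamma$-invariant and robust.
\end{lem}

\begin{proof}
The field $Q$ is an equivariant function of $F$, which gives invariance. Fix $t>0$ and an arc $J$. Put $N=\sqrt t\,\re\mathcal PW$, $Y=F+N$ and $T=T_F+\sqrt t\,W$, so that $Y=\re\mathcal PT$. Define
$$\tilde\Theta(g)=\frac{\varpi(g)e^{iY(gu)}}{\E e^{iN(u)}},\qquad\tilde\Psi(gz_0)=\int_K\tilde\Theta(gk)\,dk.$$
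The mean of $\tilde\Theta$ is again $m$.

\emph{Step 1: the noise cancels.} We claim that
\begin{equation}\label{cancel}
Q=\Pi\tilde\Psi-im\hat uY.
\end{equation}
Since $\Pi N=N$, this says that $\Pi\Psi'=0$ for $\Psi'=\tilde\Psi-\Psi-im\hat uN$.

Take $\Xi=\Xi_0e^{iN(u')}$, where $\Xi_0$ is a bounded function of $F$ and $u'$ is another real measure of finite support. Such variables span a dense subspace of $L^2(\sigma(F,N))$. Put $\varrho(g)=\E[N(u')N(gu)]$ and $c'=\E e^{iN(u')}$. For $g=k_\theta d_\tau$, Gaussian integration gives
\begin{align*}
\E[\Xi\Psi'(gz_0)]&=c'\int_K\E\big[\Xi_0\big(\Theta(gk)(e^{-\varrho(gk)}-1)+m\varrho(gk)\big)\big]\,dk\\
&=-c'\int_K\varrho(gk)\,\E[\Xi_0(\Theta(gk)-m)]\,dk+O(e^{-\tau}).
\end{align*}
The functions $\theta\mapsto e^{\tau/2}\varrho(k_\theta d_\tau k)$ are uniformly bounded and uniformly Lipschitz, by the bounds on $\varphi_\lambda$ and $\varphi'_\lambda$. Lemma \ref{mixing} therefore gives $\langle\E[\Xi\Psi']\rangle_v=o(e^{-\tau/2})$ for every $v$. By Lemmas \ref{projection} and \ref{unique}, $\E[\Xi\,\Pi\Psi']=0$. This proves \eqref{cancel}.

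\emph{Step 2: one arc suffices.} Let $\Omega_M$ be the event that the Sobolev norm $\|T\|_{H^{-M}}$ is at most $M$. Let $\Xi$ be bounded and supported on $\Omega_M$, with $\E[\Xi\mid\mathcal A_{J,t}]=0$. Choose $\chi\in C_c^\infty(J)$ equal to $1$ on an open arc $J'$, and write
$$Y=Y_1+Y_2,\qquad Y_1=\re\mathcal P(\chi T),\quad Y_2=\re\mathcal P((1-\chi)T).$$
The field $Y_1$ is $\mathcal A_{J,t}$-measurable.

Fix $v\in C_c^\infty(J')$, and let $g=k_\theta d_\tau k$ with $\theta$ in the support of $v$. Away from its singularity, $e^{\tau/2}$ times the Poisson kernel is bounded in $C^\infty$ as $\tau\to\infty$. Hence $e^{\tau/2}Y_2(gu)$ is bounded on $\Omega_M$. For the same reason, the functions $v(\theta)\,\Xi\,e^{\tau/2}Y_2(gu)$, for large $\tau$, form a precompact family in $L^2(S^1\times\Omega)$.

Since $\tilde\Theta(g)e^{-iY_2(gu)}$ is $\mathcal A_{J,t}$-measurable,
$$\E[\Xi\tilde\Theta(g)]=\E\big[\Xi\tilde\Theta(g)(1-e^{-iY_2(gu)})\big]=i\,\E[\Xi\tilde\Theta(g)Y_2(gu)]+O(e^{-\tau}).$$
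Integrate against $v$, apply Lemma \ref{mixing}, and then integrate over $k$. Since $\E[\Xi Y_1]=0$, we obtain
$$\big\langle\E[\Xi\tilde\Psi]\big\rangle_v=im\hat u\,\big\langle\E[\Xi Y]\big\rangle_v+o(e^{-\tau/2}).$$
The function $\E[\Xi Y]$ is a solution of at most exponential growth, so \eqref{asymp} applies to it. Lemma \ref{projection} and \eqref{cancel} now give $\langle\E[\Xi Q]\rangle_v=o(e^{-\tau/2})$. By Lemma \ref{unique}, $\E[\Xi Q(z)]=0$ for all $z$.

This holds for every $\Xi$ as above, so $Q(z)$ agrees on $\Omega_M$ with an $\mathcal A_{J,t}$-measurable variable. The probability of $\Omega_M$ tends to one as $M\to\infty$. Thus $Q(z)$ is $\mathcal A_{J,t}$-measurable.
\end{proof}

\begin{proof}[Proof of Proposition \ref{classify} assuming Proposition \ref{main}]
By Lemma \ref{robust} and Proposition \ref{main}, $Q$ is deterministic for every choice of $u$ and $\varpi$. It is therefore a smooth $\Gamma$-invariant function.

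First take $\varpi=1$ and $u=c_1\delta_{z_0}$, with $c_1\ne0$ so small that $m\neq0$. Then $F=(\Pi\Psi-Q)/(imc_1)$ belongs to $\mathcal H$. Put $\phi=\E F$, $F_0=F-\phi$ and $\sigma=\|F_0\|$.

For general $u$ and $\varpi$, the field $Q$ is orthogonal to $F_0$. Since $\Pi F_0=F_0$, this gives $\langle\Psi,F_0\rangle=im\hat u\sigma^2$, that is,
$$\int_{\Gamma\backslash G}\varpi(g)\,\E\big[e^{iF(gu)}(F_0(gz_0)-i\sigma^2\hat u)\big]\,dg=0.$$
The expectation is continuous in $g$ and $\varpi$ is arbitrary, so it vanishes for every $g$. Replacing $u$ by $g^{-1}u$, we find that for all $z$
$$\E\big[F_0(z)e^{iF_0(u)}\big]=i\sigma^2\sum_jc_j\varphi_\lambda(d(z,z_j))\,\E e^{iF_0(u)}.$$
This is Stein's identity. Taking $z=z_1,\dots,z_l$ gives a first order system for the characteristic function of $(F_0(z_j))_j$. Its only solution is the Gaussian one with covariance $\sigma^2\varphi_\lambda$.
\end{proof}

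\section{Entropy estimates}\label{entropy}
We now prove Proposition \ref{main}. Fix a typical limit, and let $\rho$ be uniform on the set $\mathcal E_n$ of Definition \ref{typical}. By Lemma \ref{covers},
\begin{equation}\label{full}
\Ent(\rho)\geq(2\g-1)\log n!-o(n).
\end{equation}
The relation
\begin{equation}\label{face}
b(ai)=\mathsf c\,a(bi)
\end{equation}
determines $\rho(b)$ on a block from its value at the first point, once the other generators are known. Recording one element of $[n]$ for each block costs $o(n)$ in entropy.

A \emph{colouring} is a measurable map $\xi$ from $C^\infty(\HH)$ to a finite set. Put
$$\xi_l=(\xi,\xi\circ a,\dots,\xi\circ a^{l-1}),\qquad h(\xi)=\lim_l\frac{\Ent(\xi_l)}l=\inf_l\frac{\Ent(\xi_l)}l,$$
the entropies being taken under $\mu$. We call $\xi$ \emph{regular} if it is continuous $\mu$-almost everywhere. In that case the empirical law of $\xi_l(f_i)$, $i\in[n]$, tends to the law of $\xi_l$. Every colouring can be approximated in measure by regular ones with the same range, and $h$ is continuous under such approximation.

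\subsection{Factors of zero entropy}
\begin{lem}\label{zero}
Let $\mathcal T\subset\sigma(F)$ be $\Gamma$-invariant. If $h(\xi)=0$ for every $\mathcal T$-measurable colouring, then $\mathcal T$ is trivial.
\end{lem}

\begin{proof}
We show that every colouring satisfies
\begin{equation}\label{mutual}
\Inf(\xi;\xi\circ a_1)\le h(\xi).
\end{equation}
We may assume that $\xi$ is regular. Let $\mathbf y=(\xi(f_i))_{i\in[n]}$. Cut the cycles of $\rho(a)$ into words of length $l$, using the best of the $l$ possible offsets. Counting sequences of words with given frequencies gives $\Ent(\mathbf y\mid\rho(a))\le n\Ent(\xi_l)/l+o(n)$.

By \eqref{full} and \eqref{face}, $\Ent(\rho(a_1)\mid\rho(a))\geq\log n!-o(n)$. Hence
$$\Ent(\rho(a_1)\mid\mathbf y)\geq\log n!-nh(\xi)-o(n).$$
On the other hand, let $n_x$ be the number of points of colour $x$. The number of permutations sending exactly $n_{xy}$ points of colour $x$ to points of colour $y$ is $\prod n_x!^2/\prod n_{xy}!$. There are polynomially many arrays $(n_{xy})$, so Stirling's formula gives
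$$\Ent(\rho(a_1)\mid\mathbf y)\le\log n!-n\Inf(\xi;\xi\circ a_1)+o(n).$$
This proves \eqref{mutual}. If $\xi$ is $\mathcal T$-measurable, apply it to the pair $(\xi,\xi\circ a_1^{-1})$. We get $\Ent(\xi)=0$.
\end{proof}

\subsection{Cutting the cover}
Fix $\delta,\vartheta\in(0,1/2)$. Given $\rho$, make the following independent choices. Select each block with probability $\delta$, and let $S$ be the union of the selected blocks. Order the blocks by independent uniform labels in $[0,1]$. Mark each $i\in[n]$ with probability $\vartheta$.

Evaluating the right-hand side of \eqref{face} at $i$ uses two entries of the permutation $\rho(a_1)$. The entry with argument $w_1i$ is used forwards, and the entry with argument $w_2i$ is used backwards, where
$$w_1=a_1^{-1}ba,\qquad w_2=b_1^{-1}w_1.$$
So the forward entry of $i$ is the backward entry of $wi$, where $w=w_2^{-1}w_1$. This element is conjugate to $b_1$, and hence lies outside $\langle a\rangle$. Define
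$$D=\{i\in S:\ i\text{ is marked},\ wi\in S,\text{ and the block of }i\text{ strictly precedes that of }wi\}.$$

We \emph{hide} the entries of $\rho(b)$ with argument in $S$ and the entries of $\rho(a_1)$ with argument in $w_1D$. The corresponding sides of tiles are also called hidden. Let $\OO$ consist of all remaining entries of the generators, the sets $S,D,w_1D$, and the order of the blocks. Note that $\OO$ determines the set $bS$.

For a regular colouring $\xi$, let $\mathbf x$ record the colours as seen from the two sides of the cut:
$$\mathbf x=\Big((\xi(f_i))_{i\in S},\ (\xi(f_{b^{-1}j}))_{j\in bS}\Big).$$

\begin{lem}\label{lower}
We have $\Ent(\mathbf x\mid\OO)\geq\delta n\,h(\xi)-4nH_2(\vartheta)-o(n)$.
\end{lem}

\begin{proof}
If $i\notin S$, the right-hand side of \eqref{face} uses no hidden entry of $\rho(a_1)$. So the visible part of $\rho(b)$ is determined by the other data in $\OO$ and one value per block. The visible part of $\rho(a_1)$ has at most $n!/|D|!$ possible values once $w_1D$ is given. Each of $D$ and $w_1D$ has entropy at most $nH_2(\vartheta)$. Therefore
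$$\Ent(\OO)\le(2\g-1)\log n!-\E\log|D|!+2nH_2(\vartheta)+o(n),$$
and \eqref{full} gives
\begin{equation}\label{hidden}
\Ent(\rho\mid\OO)\geq\E\log|D|!-2nH_2(\vartheta)-o(n).
\end{equation}

Next we encode $\rho$ given $\OO$ and $\mathbf x$. First record $\rho(b)$ at the first point of every block. Split each selected block into \emph{stretches} by cutting just after each point of $D$. We determine $\rho(b)$ on the stretches in order.

When a point is reached, its backward entry is either visible or is the forward entry of a point of $D$ in an earlier block. In the second case it is already known, by induction. Consequently \eqref{face} propagates $\rho(b)$ from the first point of a stretch to its last. If the last point $i'$ lies in $D$, its forward entry is determined by \eqref{face} as soon as $b(ai')$ is known. At the end of a block this value has already been recorded.

It remains to specify $bi$ for the first point $i$ of each stretch which does not begin a block. Let $l$ be the length of the stretch. Call $j$ a \emph{candidate} if the points
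$$j,\ \mathsf ca\,j,\ \dots,\ (\mathsf ca)^{l-1}j$$
can be computed from the entries known so far, lie in $bS$, and carry in $\mathbf x$ the same colours as $i,ai,\dots,a^{l-1}i$. The list of candidates is known, and it contains $bi$. Every candidate satisfies $\xi_l(f_{b^{-1}j})=\xi_l(f_i)$. So there are at most $np_l(i)$ candidates, where $p_l(i)$ is the empirical frequency of the word $\xi_l(f_i)$ in $[n]$.

There are at most $|D|$ such stretches. Specifying each value by its place in the list gives
\begin{equation}\label{code}
\Ent(\rho\mid\OO,\mathbf x)\le\E|D|\log n-\E\sum_{\text{stretches}}\log\frac1{p_l(i)}+o(n),
\end{equation}
the sum being over these stretches. By concavity,
$$\E\big[|D|\log n-\log|D|!\big]\le n\vartheta\log(e/\vartheta)\le2nH_2(\vartheta).$$

To estimate the sum, fix $l$. Since $w\notin\langle a\rangle$, we have $wa^kw^{-1}\notin\langle a\rangle$ for $k\ne0$. By Lemma \ref{covers}, for all but $o(n)$ indices $i$, the points $a^ki$ with $-1\le k<l$ share one block, while the points $wa^ki$ lie in distinct other blocks. For such $i$, given $\rho$, a stretch of length $l$ begins at $i$ with probability
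$$q_l=\delta\int_0^1\pi_x^2(1-\pi_x)^{l-1}\,dx,\qquad\pi_x=\vartheta\delta(1-x).$$
We have $\sum_llq_l=\delta$. Also $n^{-1}\sum_i\log(1/p_l(i))\to\Ent(\xi_l)\geq lh(\xi)$. As there are finitely many words of length $l$, omitting $o(n)$ indices does not change this limit. All terms being non-negative, the expected sum in \eqref{code} is at least $\delta nh(\xi)-o(n)$.

The lemma follows from \eqref{hidden}, \eqref{code} and the inequality $\Ent(\mathbf x\mid\OO)\geq\Ent(\rho\mid\OO)-\Ent(\rho\mid\OO,\mathbf x)$.
\end{proof}

\subsection{Recovering a robust colouring}
Fix an integer $k\geq4/\kappa$ and a disc $P'$ containing $P$.

\begin{lem}\label{channel}
Let $\psi$ be a random function with $\E\|\psi\|_{C^k(P')}^\kappa\le C$, and let $W'$ be an independent real white noise on $P$. Then
$$\Inf(\psi;\psi|_P+\sqrt t\,W')\le\eta(t),$$
where $\eta(t)\to0$ as $t\to\infty$, and $\eta$ depends only on $C$, $\kappa$, $k$ and $P'$.
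\end{lem}

\begin{proof}
The ball of radius $2^j$ in $C^k(P')$ has a $1$-net in $L^2(P)$ whose cardinality has logarithm $O(2^{2j/k})$. Fix $A\geq1$. If $\|\psi\|_{C^k}\le A$, put $\tilde\psi=0$. Otherwise let $\tilde\psi$ be a nearest point of the net for the least admissible $j$. The moment bound gives $\Ent(\tilde\psi)=O(A^{-\kappa/2})$. The capacity bound for the Gaussian channel then gives
$$\Inf(\psi;\psi|_P+\sqrt t\,W')\le\Ent(\tilde\psi)+\frac{\E\|\psi-\tilde\psi\|_{L^2(P)}^2}{2t}=O(A^{-\kappa/2}+A^2/t).$$
Take $A=t^{1/4}$.
\end{proof}

\begin{lem}\label{upper}
Let $\xi^0$ be a colouring with $q$ values, measurable with respect to a robust $\sigma$-algebra. Let $0<\epsilon<1/12$, and let $\xi$ be a regular colouring with the same range and $\mu(\xi\ne\xi^0)\le\epsilon$. There is $\delta>0$ such that, for all sufficiently small $\vartheta$ and all large $n$,
$$\Ent(\mathbf x\mid\OO)\le2\delta n\big(\epsilon+H_2(6\epsilon)+6\epsilon\log q\big).$$
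\end{lem}

\begin{proof}
We choose parameters in the order $t,V,R_0,\delta,t',R,\vartheta$, and let $n\to\infty$ last.

\emph{Step 1: a cheap observation of $f$.} Let $S^*$ be the set of tiles which can be reached from $S\cup bS$ in at most $4\g$ steps across visible sides. It is determined by $\OO$. Given $\rho$, each tile belongs to $S^*$ with probability between $\delta$ and $C\delta$. Observe
$$Z_1=f+\sqrt t\,W_1\ \text{ on the tiles of }S^*,\qquad Z_2=f+\sqrt{t'}\,W_2\ \text{ on all tiles},$$
with independent real white noises, and put $Z=(Z_1,Z_2)$.

Mutual information is subadditive over tiles, because the noises are independent, and it is concave in the input law. By Lemma \ref{moment} and elliptic estimates, the averaged input laws, on $S^*$ and on all tiles, satisfy the hypothesis of Lemma \ref{channel} with a constant independent of $\delta$. Therefore
\begin{equation}\label{cheap}
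\Inf(\mathbf x;Z\mid\OO)\le C\delta n\,\eta(t)+n\,\eta(t')\le2\epsilon\delta n.
\end{equation}
Here $t$ is chosen so that $C\eta(t)\le\epsilon$, and $t'$ will be chosen so that $\eta(t')\le\epsilon\delta$.

We will construct a rule which guesses $\xi(f_i)$ from $\OO$, $Z$ and the index $i\in S$, by working in $\HH_+$. Working in $\HH_-$, the same construction guesses $\xi(f_i)$ from $\OO$, $Z$ and the index $bi$, with $b^{-1}P$ as the initial tile. We describe the first rule.

\emph{Step 2: a formula for boundary values.} Put $t_1=C_2t$, where $C_2$ is a constant depending only on $X$ and $\Lambda$, fixed in Step 3. By robustness and martingale convergence, there are a finite-dimensional space $V\subset C_c^\infty(J_+)$ and a Borel map $\Phi$ such that
\begin{equation}\label{denoise}
\mathbb P\big(\Phi((T_F+\sqrt{t_1}\,W)|_V)\ne\xi(F)\big)\le2\epsilon.
\end{equation}
We give $V$ the $L^2$ norm. For $v\in V$ let
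$$\alpha_v=\chi_0(\tau)\,e^{-s\tau}\sum_{j=0}^{j_0}e^{-2j\tau}v_j(\theta),\qquad v_0=v.$$
The $v_j$ are given by the recursion in the proof of Lemma \ref{unique}. They depend linearly on $v$ and are supported in its support, and $L\alpha_v=O(e^{-2j_0\tau})$. The cutoff $\chi_0$ equals $1$ for large $\tau$, and is chosen so that every $\alpha_v$ is supported in $\HH_+$ at distance at least $1$ from $\ell$. We take $j_0$ large in terms of \eqref{growth}. Green's formula and \eqref{asymp} give
\begin{equation}\label{green}
T_F(v)=c_0\int_\HH F\,L\alpha_v,\qquad c_0=(-irc_s)^{-1},
\end{equation}
and the integral converges absolutely almost surely.

\emph{Step 3: moving the formula to the cuts.} Let $R>R_0$ be large. The components of the complement of all the lines are arranged as a tree. So each tile meeting $B(2R)$ is joined to $P$ by a chain of adjacent tiles which crosses only lines separating the two. Choose $R'$ so that $B(R')$ contains such chains, and all tiles within $4\g$ steps of $B(2R)$.

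Call $i\in S$ \emph{good} if the following hold for the map $\iota_i$.
\begin{enumerate}
\item It is injective on $B(R')$. Inside this ball, the sides on any one line belong to one block, and different lines belong to different blocks. We call the lines whose block is selected \emph{cut lines}.
\item There is no hidden side of type $a_1$ in $B(R')$.
\item No cut line other than $\ell$ meets $B(R_0)$.
\end{enumerate}
Condition (1) fails for $o(n)$ indices, by Lemma \ref{covers}. For the other indices, given $\rho$ and $i\in S$, condition (3) fails with probability $O_{R_0}(\delta)$ and condition (2) with probability $O_{R}(\vartheta)$. We choose $\delta$ and $\vartheta$ to make both at most $\epsilon$.

Let $i$ be good, and let $U$ be the component of the complement of the cut lines which contains the interior of $P$. By following visible sides, $\OO$ determines $U\cap B(2R)$ and the restriction of $\iota_i$ to this set.

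Fix thin, disjoint, $\Gamma$-equivariant collars about the lines. Let $\psi$ be a smooth cutoff supported in $U$ and equal to $1$ on $U$ outside the collars of the cut lines, with a fixed profile in each collar. The parts of these collars in $U\cap B(2R)$ are mapped by $\iota_i$ into tiles of $S^*$. Let $\chi_R(\tau)$ equal $1$ for $\tau\le R$ and $0$ for $\tau\geq2R$, with its first two derivatives $O(1/R)$. Then
$$L(\psi\chi_R\alpha_v)=\psi\chi_RL\alpha_v+\beta_1+\beta_2,\qquad\beta_1=[\Delta,\psi](\chi_R\alpha_v),\quad\beta_2=\psi[\Delta,\chi_R]\alpha_v.$$
Integrating against $f_i$, we get
\begin{equation}\label{sample}
-\int f_i(\beta_1+\beta_2)=\int f_i\,\psi\chi_RL\alpha_v+O_{V,R}\Big(|\lambda_f-\lambda|\,\|v\|\sup_{B(2R)}|f_i|\Big).
\end{equation}

We now bound the two kernels. For large $\tau$,
$$|\alpha_v|+|\nabla\alpha_v|\le Ce^{-\tau/2}\big(|v(\theta)|+C_Ve^{-\tau}\|v\|\big).$$
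It follows that $\|\beta_2\|_2^2\le C_V\|v\|^2/R$.

For $\beta_1$, let $\ell'\ne\ell$ be a boundary line of $U$, at distance $d\geq R_0$ from $z_0$. Let $J_{\ell'}$ be the arc which it cuts off, so that $|J_{\ell'}|\asymp e^{-d}$. The integral of $e^{-\tau}$ over the collar of $\ell'$ is $O(e^{-d})$. On this collar, $\theta$ stays within $O(e^{-d})$ of $J_{\ell'}$. So the collar contributes at most
$$C\int_{J_{\ell'}}\big(|v(\theta)|^2+C_Ve^{-2R_0}\|v\|^2\big)\,d\theta$$
to $\|\beta_1\|_2^2$. The arcs $J_{\ell'}$ are disjoint. For $R_0$ large in terms of $V$, we conclude that
$$\|\beta_1\|_2^2\le C_1\|v\|^2,$$
with $C_1$ \emph{independent of $V$, $\delta$ and $R$}.

In the left-hand side of \eqref{sample}, replace $f$ by $Z_1$ in the term with $\beta_1$ and by $Z_2$ in the term with $\beta_2$. Then multiply by $c_0$. The result is a linear functional on $V$ which is determined by $\OO$, $Z$ and $i$. Its noise is centred Gaussian, with covariance determined by $\OO$ and $i$. Its variance at $v$ is at most
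$$|c_0|^2(C_1t+C_Vt'/R)\|v\|^2\le\tfrac12C_2t\|v\|^2,$$
if $C_2=4|c_0|^2C_1$ and $R$ is large. Adding independent Gaussian noise, we can make the total noise have exactly the law of $\sqrt{t_1}\,W|_V$. Our guess is the value of $\Phi$ at the resulting functional. Where the construction cannot be carried out, we guess arbitrarily.

\emph{Step 4: the error rate.} For good $i$ we have $\psi\chi_R=1$ on the part of the support of $\alpha_v$ in $B(R_0-1)$. So the main term in \eqref{sample} differs from $\int_{B(R_0-1)}f_i\,L\alpha_v$ by at most
$$\int_{B(2R)\setminus B(R_0-1)}|f_i|\,|L\alpha_v|.$$
These last two integrals are continuous functions of $f_i$ alone, and $\mathbb P(i\in S\mid\rho)=\delta$. As $n\to\infty$, we may therefore replace $f_i$ by $F$ in estimating the proportion of errors. The error term in \eqref{sample} tends to zero in probability.

By \eqref{green}, as $R_0\to\infty$, the first integral times $c_0$ tends to $T_F(v)$ and the second tends to zero, uniformly in $R$. A small shift changes the law of $\sqrt{t_1}\,W|_V$ only slightly in total variation. Thus, for $R_0$ large, these approximations add at most $\epsilon$ to the error probability in \eqref{denoise}.

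Including the indices which are not good, each of the two rules makes at most $6\epsilon\delta n$ errors in expectation, for large $n$. Since $\E|S|=\delta n$, Fano's inequality and concavity give
$$\Ent(\mathbf x\mid\OO,Z)\le2\delta n\big(H_2(6\epsilon)+6\epsilon\log q\big).$$
Adding \eqref{cheap} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
A $\Gamma$-invariant colouring has $h(\xi)=0$, so ergodicity follows from Lemma \ref{zero}.

Let $\mathcal T$ be invariant and robust, and let $\xi^0$ be a $\mathcal T$-measurable colouring. Choose $\xi$ and $\delta$ as in Lemma \ref{upper}, and compare with Lemma \ref{lower}. Letting $n\to\infty$ and then $\vartheta\to0$, we find
$$h(\xi)\le2\big(\epsilon+H_2(6\epsilon)+6\epsilon\log q\big).$$
Letting $\epsilon\to0$ gives $h(\xi^0)=0$. By Lemma \ref{zero}, $\mathcal T$ is trivial.
\end{proof}

\section{Concluding the proofs of the main results}\label{conclusion}
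\subsection{Nodal sets of the Gaussian wave}
The vector $(\BB_\lambda,\nabla\BB_\lambda)$ at a point is non-degenerate. By Bulinskaya's lemma \cite{AW}, almost surely $\BB_\lambda$ has no singular zero. The gradient is independent of the value and has covariance $\lambda/2$ times the identity. So the Kac--Rice formula \cite{AW} gives
\begin{equation}\label{rice}
\E\,\mathcal L(\BB_\lambda,U)=\frac{\sqrt\lambda}{2\sqrt2}\vol(U).
\end{equation}
Let $\mathcal D(F,z)$ be the nodal domain of $F$ containing $z$, and define
$$\nu(\lambda)=\E\big[1/\vol\mathcal D(\BB_\lambda,z_0)\big],\qquad1/\infty=0.$$
By the Faber--Krahn inequality in bounded geometry, for eigenvalues in $\Lambda$, all nodal domains on $\HH$ and on the covers $X_\rho$ have area at least $c$.

\begin{lem}\label{domains}
Almost surely, every unbounded nodal domain of $\BB_\lambda$ has infinite area. The function $\nu$ is positive and continuous.
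\end{lem}

\begin{proof}
Let each point of a domain $\mathcal D$ of finite area send mass, with density $1/\vol(\mathcal D)$, to all points within distance $1$ of $\mathcal D$. A point then receives at most the number of domains meeting the unit ball around it. This is at most a constant plus the number of zeros on the boundary circle, which has finite mean by Rice's formula. By the mass transport principle for the unimodular group $G$, the mass sent also has finite mean. It would be infinite if $\mathcal D$ were unbounded. This proves the first assertion.

Consequently the functional $1/\vol\mathcal D(\cdot,z)$ is continuous at almost every sample of $\BB_\lambda$. Indeed, a bounded domain with regular boundary is stable under small $C^1$ perturbations. A domain of infinite area contains compact connected sets of arbitrarily large area, and these persist. Since the law of $\BB_\lambda$ is continuous in $\lambda$, so is $\nu$.

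Finally, $\varphi_\lambda(d(z_0,\cdot))$ lies in the support of $\BB_\lambda$. It changes sign, because $\lambda>1/4$, so $z_0$ lies in a stable bounded domain. Hence $\nu(\lambda)>0$.
\end{proof}

\subsection{Proof of Theorems \ref{nodal} and \ref{berry}}
Suppose that one of the conclusions fails, with probability bounded below, along a subsequence. For each exceptional $\rho\in\mathcal G_n$ choose a normalised eigenfunction $f$ for which it fails.

By Lemma \ref{moment} and elliptic estimates, the pairs $(\lambda_f,\mu_f)$ lie in a fixed compact metric space. Pass to a subsequence along which their distributions converge, and choose a point $(\lambda,\mu)$ in the support of the limit. Taking neighbourhoods of this point which shrink sufficiently slowly, we obtain sets $\mathcal E_n$ of exceptional covers as in Definition \ref{typical}.

By Proposition \ref{classify}, $\mu$ is the law of $\phi+\sigma\BB_\lambda$. Since $\lambda\in\Lambda$ is not an eigenvalue of $X$, we have $\phi=0$. Since the limit is not almost surely zero, $\sigma>0$. Thus, uniformly on $\mathcal E_n$,
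\begin{equation}\label{limit}
\mu_{f/\sigma}\longrightarrow\BB_\lambda,\qquad\lambda_f\longrightarrow\lambda.
\end{equation}
We check that \eqref{limit} implies all three conclusions for large $n$, which is a contradiction. For Theorem \ref{berry} this is immediate, as $\BB_{\lambda_f}\to\BB_\lambda$ in law.

For the nodal domains, write
$$\frac{\mathcal N(f)}{\vol(X_\rho)}=\frac1{n\vol(P)}\sum_i\int_P\frac{dz}{\vol\big(\iota_i\mathcal D(f_i,z)\big)}.$$
The integrand is bounded. On any fixed ball, $\iota_i$ is injective for all but $o(n)$ indices. By \eqref{limit} and the stability argument in Lemma \ref{domains}, for $i$ uniform in $[n]$ the integrand converges in law to $1/\vol\mathcal D(\BB_\lambda,z)$. Hence the left-hand side tends to $\nu(\lambda)$. As $\nu$ is continuous, this gives part (1) of Theorem \ref{nodal}.

For the length, let $\tilde B\subset P$ be the lift of $B$. Almost surely the nodal set of $\BB_\lambda$ is regular and meets $\partial P$ and $\partial\tilde B$ in finite sets. So $\mathcal L(\cdot,P)$ and $\mathcal L(\cdot,\tilde B)$ are almost surely continuous functionals. Let $A$ be a large number which is not an atom of the law of $\mathcal L(\BB_\lambda,P)$. Let $E$ be the union of the tiles $i$ with $\mathcal L(f_i,P)>A$. By \eqref{limit},
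\begin{align*}
\vol(E)/\vol(X_\rho)&\longrightarrow\mathbb P\big(\mathcal L(\BB_\lambda,P)>A\big),\\
n^{-1}\mathcal L\big(f,\pi^{-1}(B)\setminus E\big)&\longrightarrow\E\big[\mathcal L(\BB_\lambda,\tilde B);\ \mathcal L(\BB_\lambda,P)\le A\big].
\end{align*}
For $A$ large, the first limit is less than $\varepsilon$. By \eqref{rice}, the second is within $\varepsilon/2$ of $\sqrt\lambda\vol(B)/(2\sqrt2)$. This gives part (2) and completes the proof. \qed

\end{document}
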